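\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\numberwithin{equation}{section}

\begin{document}

\title{Stability of the collapse of Whitney spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Lagrangian sphere in $\C^m$, $m\ge2$, which is $C^1$-close to a Whitney sphere shrinks to a point at the first singular time of its mean curvature flow. No symmetry is assumed. Asymptotically the sphere is a doubly covered round disc whose sheets are joined by grim reapers. As a consequence, the same holds for all closed connected Lagrangian submanifolds with $|A|^2\le(\frac{3}{m+2}+\delta)|H|^2$, where $\delta>0$ depends only on $m$.
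\end{abstract}

\maketitle

\section{Introduction}

We write points of $\C^m$ as $z=x+iy$ with $x,y\in\R^m$, denote multiplication by $i$ by $J$, and assume $m\ge2$. An immersion into $\C^m$ is \emph{Lagrangian} when $J$ maps its tangent spaces onto its normal spaces. Its second fundamental form $A$ and mean curvature vector $H$ then satisfy
\begin{equation}\label{pinch}
|A|^2\ge\frac{3}{m+2}|H|^2 .
\end{equation}
A connected Lagrangian with equality everywhere is either totally geodesic or, up to a dilation and a unitary motion, an open part of the \emph{Whitney sphere}
$$\Sp^m\subset\R\times\R^m\to\C^m,\qquad (u_0,u)\mapsto\frac{1+iu_0}{1+u_0^2}\,u ;$$
see Ros and Urbano \cite{RU} and Borrelli, Chen and Morvan \cite{BCM}. The Whitney sphere is thus the Lagrangian counterpart of the round sphere.

By theorems of Huisken \cite{Hu84} and of Andrews and Baker \cite{AB}, a closed submanifold that is sufficiently close to being umbilic shrinks to a round point under the mean curvature flow. The flow preserves the Lagrangian condition, and it is natural to ask for a Lagrangian version of these theorems. The usual methods do not apply. Equality in \eqref{pinch} is not preserved \cite{Sm}, and a Lagrangian sphere never forms a type-I singularity \cite{Ne07}, so there is no compact self-shrinker to perturb.

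Earlier results on the Whitney sphere use that it is \emph{equivariant}, that is, invariant under the diagonal action of $O(m)$. This reduces the problem to a flow of plane curves. Savas-Halilaj and Smoczyk \cite{SS} considered equivariant spheres with
\begin{equation}\label{ricci}
\operatorname{Ric}\ge c\,|z|^2 g\qquad\text{for some }c>0,
\end{equation}
a class containing the Whitney sphere. They found a type-II blow-up which is a \emph{grim reaper cylinder}, by which we mean a submanifold similar to
$$\G=\{x_1=\log\sin y_1,\ 0<y_1<\pi,\ y_2=\dots=y_m=0\}.$$
Viana \cite{Vi} showed for another equivariant class, again containing the Whitney sphere, that the flow shrinks to a point with a plane of multiplicity two as tangent flow. These results leave open whether the collapse is caused by the symmetry. A nearby sphere might become singular in one place while the rest of it survives. This is what happens for $m=1$, where a figure eight with lobes of different areas does not shrink to a point \cite{Gr}. The self-similar collapse of the Clifford torus is unstable as well \cite{ELS}.

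The question matters for Joyce's programme for the Lagrangian mean curvature flow. There, the collapse of an entire component is one of the basic singularities \cite[Principle 3.25]{Jo}, and \cite[Problem 3.27]{Jo} asks for global geometric models of it in $\C^m$. Joyce also predicted that spheres of Whitney type split off in the examples of Neves \cite{Ne13}, and this was recently confirmed by Sz\'ekelyhidi \cite{Sz}. The model we find is the following.

\begin{definition}\label{round}
Let $F:\Sp^m\times[0,T)\to\C^m$ be a maximal smooth Lagrangian mean curvature flow, let $L_t=F(\Sp^m,t)$, and put
$$R(t)=2\sqrt{(T-t)\log|\log(T-t)|},\qquad V(t)=\frac{R(t)}{2(T-t)}.$$
The flow \emph{contracts to a round double disc} if there are a point $X$ and a Lagrangian subspace $P$ such that the following holds as $t\to T$.
\begin{enumerate}[\rm(a)]
\item $R(t)^{-1}(L_t-X)$ converges in Hausdorff distance to the closed unit ball of $P$. In particular $L_t$ shrinks to $X$.
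\item $(T-t)^{-1/2}(L_t-X)$ converges smoothly on compact sets to $P$ with multiplicity two. In particular the tangent flow is unique.
\item $\max_{L_t}|A|/V(t)\to1$. There are $(m-1)$-spheres $E_t\subset\Sp^m$, whose images converge under the rescaling in {\rm(a)} to the unit sphere of $P$, with this property: if $t_n\to T$ and $q_n\in E_{t_n}$, then $V(t_n)\big(L_{t_n}-F(q_n,t_n)\big)$ subconverges smoothly, with multiplicity one, to a congruent copy of $\G$.
\item Every complete, connected, smooth pointed limit of rescalings of $L_{t_n}$, $t_n\to T$, is a plane or a grim reaper cylinder.
\end{enumerate}
\end{definition}

\begin{thma}
Let $F_0:\Sp^m\to\C^m$, $m\ge2$, be the Whitney sphere, or any equivariant Lagrangian immersion satisfying \eqref{ricci}. Then the mean curvature flow of every smooth Lagrangian immersion sufficiently $C^1$-close to $F_0$ contracts to a round double disc.
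\end{thma}

This leads to a Lagrangian analogue of the pinching theorem of \cite{AB}.

\begin{thmb}
For each $m\ge2$ there is $\delta>0$ such that every closed connected Lagrangian submanifold immersed in $\C^m$ with
$$|A|^2\le\Big(\frac{3}{m+2}+\delta\Big)|H|^2$$
is a sphere, and its mean curvature flow contracts to a round double disc.
\end{thmb}

By Theorem A, the collapse of a component, with its tangent flow of multiplicity two and its grim reapers, occurs for an open set of Lagrangian initial data in every dimension $m\ge2$. Moreover the flow restores the symmetry that the perturbation has broken. The closest stability result we know is that of Sz\'ekelyhidi \cite{Sz} for neck pinches of surfaces, where the tangent flow is a pair of transverse planes of multiplicity one. Stolarski and Su \cite{SSu} obtained precise asymptotics for other Lagrangian singularities under a symmetry assumption. The constant $\delta$ in Theorem B comes from a compactness argument and is not explicit.

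Let us outline the proof. At a late stage the sphere consists of two almost parallel sheets through a double point. Their Lagrangian angles differ by almost $\pi$, and their relative position is given by a small positive definite matrix $Q$ (Section 2). In Section 3 we show that this information near the double point forces the sheets to be joined by grim reapers along an ellipsoid $\langle x,Qx\rangle=\mathrm{const}$. No curvature bound is assumed there. We use an approximate linear relation between the angle and the height, an idea due to Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} in the setting of ancient solutions. The matrix $Q$ is a neutral mode which moves only by exponentially small amounts. In Section 4 we compute this motion from Gaussian integrals of the Gauss map. To leading order it lowers only the largest eigenvalue of $Q$, so the ellipsoid becomes round. Section 5 shows that the equivariant flows reach this regime, and Section 6 completes the proofs.

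The use of the angle as a weight in the monotonicity formula follows Neves \cite{Ne07}. For symmetric figure eights in the plane, the picture of two lines joined by grim reapers was established by Coiculescu and Schwartz \cite{CS}. The iterated logarithm is known from the work of Angenent and Vel\'azquez on cusps of curves \cite{AV}, and of Herrero and Vel\'azquez on the supercooled Stefan problem \cite{HV}.

\section{Lagrangian lenses}

\subsection{Basic facts}
Let $L_t$ be a Lagrangian mean curvature flow of spheres. Functions, integrals and components are understood on the domain $\Sp^m$. Put $\Box=\partial_t-\Delta$. The Lagrangian angle $\theta$, defined by $dz_1\wedge\dots\wedge dz_m=e^{i\theta}d\mathrm{vol}$, can be chosen real valued, and
$$H=J\nabla\theta,\qquad\Box\theta=0,\qquad\Box z=0;$$
see \cite{Sm}. A unitary change of coordinates adds a constant to $\theta$. Let
$$\Phi=\big(4\pi(t_0-t)\big)^{-m/2}\exp\Big(-\frac{|z-z_0|^2}{4(t_0-t)}\Big)$$
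be the backward heat kernel with centre $(z_0,t_0)$. Huisken's monotonicity formula \cite{Hu90}, with a weight $u$, reads
\begin{equation}\label{mono}
\frac{d}{dt}\int_{L_t}u\,\Phi=\int_{L_t}\big(\Box u-u|W|^2\big)\Phi,\qquad W=H+\frac{(z-z_0)^\perp}{2(t_0-t)}.
\end{equation}
Hence, if $u$ is vector valued and $\Box u=0$, then $\int|u|\Phi$ is non-increasing and bounds $|u|$ at each point of $L_{t_0}$ lying over $z_0$.

We fix a number $\Lambda$ which bounds the oscillation of $\theta$ and all the integrals $\int\Phi$ at the initial time, and therefore at all times. The region $|z-z_0|\ge k\sqrt{t_0-t}$ then contributes at most
\begin{equation}\label{tail}
2^{m/2}\Lambda e^{-k^2/8}
\end{equation}
to $\int\Phi$. In Sections 2--4, constants $C$ depend only on $m$ and $\Lambda$.

Let $\dd$ be the distance of the tangent plane from $\R^m$ in the Grassmannian, and let $M$ be the matrix
$$M_{kl}=\langle\nabla x_k,\nabla y_l\rangle .$$
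If the tangent plane is the graph of a symmetric matrix $S$, then $M=S(I+S^2)^{-1}$. The Bochner formula and the Gauss equation give
$$\Box M_{kl}=-2\langle\nabla^2x_k,\nabla^2y_l\rangle+2\langle A(\nabla x_k,\cdot),A(\nabla y_l,\cdot)\rangle .$$
Here $\nabla^2x_k=\langle A,e_k\rangle$, $\nabla^2y_l=\langle A,Je_l\rangle$ and $|e_k^\perp|=|\nabla y_k|\le C\dd$. So $\Box M$ is a quadratic form in $A$ whose coefficients depend smoothly on the tangent plane, and
\begin{equation}\label{M}
|M|\le C\dd,\qquad|\Box M|\le C\dd|A|^2,\qquad\big||\nabla M|^2-|A|^2\big|\le C\dd|A|^2 .
\end{equation}

\subsection{Graphs of small slope}
Since $\Sp^m$ is simply connected, $y\cdot dx=df$ for a function $f$. By Cartan's formula we can normalize it so that $\partial_tf=\theta+y\cdot dx(H)$. A graphical piece of $L_t$ is given by $y=Df(x,t)$, and there, at fixed $x$,
\begin{equation}\label{graph}
\partial_tf=\theta\equiv\tr\arctan D^2f\pmod\pi .
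\end{equation}
There is $\eta=\eta(m)>0$ such that the following \emph{interior estimates} hold. If $|D^2f|\le b\le2\eta$ on a backward parabolic cylinder of radius $r$, then $|D^{2+k}f|\le C_kb\,r^{-k}$ at its centre. This follows from White's regularity theorem \cite{Wh} and the Schauder estimates. We decrease $\eta$ once more in the next proof.

\begin{lemma}\label{interior}
Write $s=t_0-t$ for some $t_0$, and let $K\ge8$. Suppose that $f$ solves \eqref{graph} on $\{|x|\le K\sqrt s,\ 0<s_1\le s\le s_0\}$ with $|D^2f|\le b\le2\eta$. Then for every $N\in\mathbb N$, at points with $s\le s_0/2$ and $|x|\le K\sqrt s/4$,
$$\sqrt s\,|D^3f|+s|D^4f|\le C_Nb\bigg[\Big(\frac{s}{s_0}\Big)^{1/4}+\Big(\frac{1+|x|/\sqrt s}{K}\Big)^N\bigg].$$
\end{lemma}

\begin{proof}
On $\mathcal D=\{|x|\le K\sqrt s/2,\ s_1\le s\le s_0/2\}$ the interior estimates give $|D^{2+k}f|\le C_kb\,s^{-k/2}$. By \eqref{M} we have $\Box|M|^2\le-|A|^2$ and $|\nabla|M|^2|\le C\eta|A|$. Together with $\Box|A|^2\le-2|\nabla A|^2+C|A|^4$, this shows that $u=e^{\kappa|M|^2}|A|^2$ satisfies
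$$\Box u\le(C-\kappa+C\kappa^2\eta^2)|A|^2u .$$
We take $\kappa=C+1$ and $\eta$ so small that $\Box u\le0$.

Let $w=c+|x|^2/s$ with $c=4mN+16N^2$. Then $\Box w\ge-2m/s$ and $|\nabla w|^2\le4w/s$, so
$$\Box(s^{-1}w^{2N})\ge s^{-2}w^{2N-1}(w-c)\ge0 .$$
The maximum principle on $\mathcal D$ yields
$$s|A|^2\le C_Nb^2\big[s/s_0+(w/K^2)^{2N}\big].$$
This bounds $D^3f$. Interpolating between this bound and $|D^5f|\le Cb\,s^{-3/2}$ on balls of radius $\sqrt s$ bounds $D^4f$.
\end{proof}

\subsection{Lenses and their double points}
Let $F:\Sp^m\to\C^m$ be Lagrangian, with two marked points $p_0\ne p_1$ that have the same image $X$. Let $P_0,P_1$ be the tangent planes at these points. Unitary affine coordinates are \emph{adapted} if $X=0$ and $P_0=\R^m$. In such coordinates we choose the orientation and $\theta$ so that $\theta(p_0)=0$. The number
$$\sigma=\frac1\pi\int_{p_1}^{p_0}y\cdot dx$$
depends neither on the path nor on the coordinates. If $P_1$ is the graph of a symmetric matrix $Q$ in adapted coordinates, we call $Q$ the \emph{opening matrix} and put
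$$\eps=\frac1m\tr Q,\qquad Q^\circ=Q-\eps I .$$
Matrices carry the Hilbert--Schmidt norm.

\begin{definition}
The marked immersion is a \emph{lens} if $\sigma>0$, $0<\eps<\eta$, and the following holds in adapted coordinates.
\begin{enumerate}
\item[\rm(L1)] $|Q^\circ|<\eps/2$ and $\theta(p_1)=\pi+\tr\arctan Q$.
\item[\rm(L2)] The part with $|z|\le\eps^{-1/4}\sqrt\sigma$ has two components, containing $p_0$ and $p_1$. They are graphs $y=Df_j(x)$, $j=0,1$, over domains star-shaped about $0$, and $|D^2f_j|<\eta$.
\item[\rm(L3)] $\mathfrak e:=\max_j\big(\sqrt\sigma\,|D^3f_j(0)|+\sigma|D^4f_j(0)|\big)<\eps^{11/10}$.
\item[\rm(L4)] $|z|<\eps^{-2}\sqrt\sigma$ everywhere.
\end{enumerate}
\end{definition}

These conditions are scale invariant. The double point is transverse, so it persists under perturbations, and being a lens is an open condition.

Suppose that $L_t$ is a lens for all $t$ in an interval. Here and below, the marked points are required to vary continuously. Then
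\begin{equation}\label{ode}
\begin{gathered}
\sigma'=-1+O(\eps)<0,\qquad\sqrt\sigma\,|X'|\le C\mathfrak e/\eps,\\
\sigma\big(|P_0'|+|P_1'|+|\eps'|\big)\le C\mathfrak e .
\end{gathered}
\end{equation}
To see this, freeze the coordinates adapted to a given time. The double point lies over a critical point $x_*(t)$ of $f_0-f_1$ with critical value $\pi\sigma$. By \eqref{graph}, $\pi\sigma'=-\theta(p_1)$ and $Qx_*'=D\partial_t(f_0-f_1)=O(\mathfrak e/\sqrt\sigma)$. The rest follows by differentiating $Df_j(x_*(t),t)$ and $D^2f_j(x_*(t),t)$.

\begin{definition}
A time $t$ is \emph{mature} if there is $t_-\in(0,t)$ such that the flow is a lens at all times in $[t_-,t]$ and
$$\sigma(t_-)>\eps(t)^{-100}\sigma(t).$$
\end{definition}

By \eqref{ode} and (L3), the quantity $\eps^{-100}\sigma$ decreases when $\eps$ is small. So maturity persists as long as the flow remains a lens with small $\eps$.

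Until the end of Section 4, $\eps$ is assumed small in terms of $m$ and $\Lambda$. We write $o(1)$ for a quantity that tends to zero with $\eps$, uniformly over all flows with the given $m$ and $\Lambda$. When an auxiliary number $\delta>0$ has been fixed, $o(1)$ may depend on it, but $C$ does not.

\begin{lemma}\label{planar}
Let $t$ be mature and $\eps=\eps(t)$. Scale so that $\sigma(t)=1$ and use coordinates adapted at time $t$. For $1\le s\le\eps^{-4}$, the part of $L_{t+1-s}$ with $|z|\le\eps^{-1/5}\sqrt s$ consists of two graphs. On them $\theta=j\pi+\tr\arctan D^2f_j$ and
$$|Df_j-jQx|+|D^2f_j-jQ|+|D^3f_j|+|D^4f_j|\le\eps^{10},\qquad j=0,1,$$
where $Q=Q(t)$. In particular $\mathfrak e(t)\le\eps^{10}$.
\end{lemma}

\begin{proof}
By \eqref{ode} and (L3), the derivative of $\eps^{-1/10}$ with respect to $\log\sigma$ is bounded. Hence, at the times $t'=t+1-s$ with $\sigma(t')\le\eps^{-100}$, we have $\eps(t')=(1+o(1))\eps$. Then \eqref{ode} also gives
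$$\sigma(t')=(1+o(1))s,\qquad|X(t')|=o(\sqrt s),\qquad\dist(P_0(t'),\R^m)=o(1).$$
By (L2), Lemma \ref{interior} applies to both sheets with $K=\eps^{-1/4}/2$, $s_0=\eps^{-100}/2$ and $b=2\eta$, and no other part of $L_{t'}$ enters the ball in question. With $N=500$ we get $|D^3f_j|+|D^4f_j|\le C\eps^{24}$ for $s\le\eps^{-4}$ and $|x|\le\eps^{-1/5}\sqrt s$. By \eqref{graph} the same bound holds for $\partial_tDf_j$ and $\partial_tD^2f_j$. Now integrate from $(0,t)$, first in time and then in space.
\end{proof}

\section{Rescaling the rim}

The definition of a lens says nothing about the region where the two sheets meet. We show that at a mature time this region is nevertheless determined. The first lemma is a regularity statement.

\begin{lemma}\label{blowup}
Let $L^n_t$, $t\in[-T_n,0]$, $T_n\to\infty$, be smooth Lagrangian mean curvature flows of spheres with a common bound $\Lambda$. Suppose that at time $-T_n$, uniformly for centres $(z_0,t_0)$ in compact subsets of $\C^m\times\R$,
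$$\int|y-\theta e_1|\Phi\to0,\quad\limsup\int|\theta|\Phi\le\pi,\quad\limsup\int|\pi-\theta|\Phi\le\pi .$$
Then a subsequence of $L_0^n$ converges smoothly on compact sets with multiplicity one. The limit is either a translate $\G+ce_1$, $c\in\R$, or consists of none, one or both of the planes $\{y=0\}$ and $\{y=\pi e_1\}$. On the limit, $\theta=y_1$.
\end{lemma}

\begin{proof}
The three functions inside the absolute values solve $\Box u=0$. By \eqref{mono} the hypotheses persist at later times. Moreover, locally uniformly in space-time, $y-\theta e_1\to0$ and $\dist(\theta,[0,\pi])\to0$. Testing the equations $\Box y_k=0$ and $\Box\theta=0$ with cut-off functions, we find that on compact sets
$$\iint\sum_{k\ge2}|\nabla y_k|^2\to0,\qquad\iint|H|^2\ \text{ is bounded}.$$
Recall that $|e_k^\perp|=|\nabla y_k|$. A Lagrangian plane containing $e_2,\dots,e_m$ is determined by its angle. So the distance from the tangent plane to the span $\Pi(z)$ of the vector fields
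$$Z_1=e^{iy_1}e_1,\quad Z_2=e_2,\quad\dots,\quad Z_m=e_m$$
tends to zero in $L^2_{\rm loc}$. These fields are orthonormal and commute. In the slab $\{0\le y_1\le\pi,\ y_2=\dots=y_m=0\}$ their leaves are the two planes and the translates $\G+ce_1$.

By \cite[Theorem 7.1]{Il}, the volume measures of a subsequence converge at every time to an integral Brakke flow $\mu_t$, which is supported in the slab. For almost every $t$, Fatou's lemma gives a further subsequence along which the two integral estimates hold on the time slice. Let $\varphi\in C_c^\infty(\C^m)$. We have $\operatorname{div}_\Pi(\varphi Z_k)=Z_k\varphi$ and $|\langle H,Z_k\rangle|\le|H||Z_k^\perp|$. Passing to the limit in the first variation formula, we obtain
$$\int Z_k\varphi\,d\mu_t=0,\qquad k=1,\dots,m.$$
Thus $\mu_t$ is locally the product of a transverse measure with the volume measure of the leaves. Its $m$-dimensional density at a point is the transverse mass of the leaf through that point. Since $\mu_t$ is integral, it is a sum of whole leaves with integer multiplicities.

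The hypotheses imply $\int y_1\Phi\,d\mu_t\le\pi$ and $\int(\pi-y_1)\Phi\,d\mu_t\le\pi$ for all centres with $t_0>t$. Let $t_0\to\infty$. A translate of $\G$ then contributes $\pi$ to both integrals, the plane $\{y=\pi e_1\}$ contributes $\pi$ to the first, and $\{y=0\}$ contributes $\pi$ to the second. So for almost every $t$ the measure $\mu_t$ is one of the configurations in the statement, with multiplicity one.

For some $r_0>0$, all these configurations have Gaussian density ratios below White's threshold \cite{Wh} at scales up to $r_0$. Given a compact subset of $\C^m\times(-\infty,0]$, choose finitely many of the above times, so that each of its points lies between $r_0^2/2$ and $r_0^2$ later than one of them. At these times the corresponding Gaussian integrals converge uniformly, by \eqref{tail}. By monotonicity, the density ratios of $L^n_t$ at all smaller scales are below the threshold too, for large $n$. White's theorem gives local curvature bounds up to time $0$. So the convergence is smooth, and the description of the limit extends to $t=0$.
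\end{proof}

For the rest of this section $t$ is mature, $\sigma(t)=1$, and the coordinates are adapted. At points with $x\ne0$ put
$$r=|x|,\qquad\omega=\frac xr,\qquad\nu=\frac{Q\omega}{|Q\omega|},\qquad v=\frac{\pi}{|Qx|},\qquad\xi=e^{i\theta}\nu .$$
By (L1), $\langle\omega,\nu\rangle\ge1/3$. We write $\nu^\perp$ for the orthogonal complement of $\nu$ in $\R^m$.

\begin{proposition}\label{local}
At every point of $L_t$ with $|z|\ge\eps^{-1/6}$,
\begin{equation}\label{height}
y=\frac\theta\pi\,Qx+o(\eps r),\qquad-o(1)\le\theta\le\pi+o(1).
\end{equation}
The tangent plane has distance $o(1)$ from $\R\xi\oplus\nu^\perp$, and
\begin{equation}\label{curv}
\langle A(\cdot,\cdot),J\,\cdot\rangle=v\big(\sin\theta\;\xi\otimes\xi\otimes\xi+o(1)\big),\quad\nabla\theta=v\big(\sin\theta\;\xi+o(1)\big).
\end{equation}
More precisely, for any sequence of such flows and points with $\eps\to0$, Lemma \ref{blowup} applies after rescaling by $v$ about the real point $x$ and rotating $\nu$ to $e_1$.
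\end{proposition}

\begin{proof}
Call the point $\bar z=\bar x+i\bar y$. Put $a=Q\bar x$ and $s=4\eps^{1/3}|\bar z|^2$. By (L4), $4\le s\le\eps^{-4}$. Lemma \ref{planar} describes $L_{t+1-s}$ in the ball of radius
$$\eps^{-1/5}\sqrt s=2\eps^{-1/30}|\bar z| .$$
On the two graphs in this ball we have $\theta=j\pi+O(\eps)$ and
$$|y-\theta a/\pi|\le C\eps\big(|x-\bar x|+\sqrt s\big).$$
Consider centres with $|z_0|\le2|\bar z|$, $|x_0-\bar x|\le\sqrt s$ and $|t_0-t|\le s/2$. Each graph contributes at most $1+o(1)$ to $\int\Phi$. Outside the ball, $|y-\theta a/\pi|\le C\eps^{-4}$ by (L4), while by \eqref{tail} the Gaussian mass there is smaller than any power of $\eps$. So at time $t+1-s$,
\begin{gather*}
\int|y-\theta a/\pi|\Phi\le C\eps\sqrt s\le C\eps^{7/6}|\bar z|,\\
\int|\theta|\Phi\le\pi+o(1),\qquad\int|\pi-\theta|\Phi\le\pi+o(1).
\end{gather*}
With the centre $(\bar z,t)$, monotonicity gives $|\bar y|\le C\eps|\bar z|$ and then \eqref{height}. In particular $|a|$ is comparable to $\eps|\bar z|$. Therefore
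$$v^2s\ge C^{-1}\eps^{-5/3},\qquad v\,\eps^{7/6}|\bar z|\le C\eps^{1/6},$$
which verifies the hypotheses of Lemma \ref{blowup} for the rescaled flows. The rescaled point $\bar z$ stays bounded. The remaining assertions hold exactly on each possible limit, so they follow by contradiction.
\end{proof}

We call $E=\{\theta=\pi/2\}$ the \emph{rim}.

\begin{proposition}\label{global}
Fix a small $\delta>0$. For each $\alpha\in[\delta,\pi-\delta]$ the map $\omega:\{\theta=\alpha\}\to\Sp^{m-1}$ is a diffeomorphism, and
\begin{equation}\label{ellipsoid}
\langle x,Qx\rangle=2\pi+o(1)\qquad\text{on }\{\delta\le\theta\le\pi-\delta\}.
\end{equation}
On all of $L_t$ we have $\langle x,Qx\rangle\le2\pi+o(1)$, $|y|\le C\sqrt\eps$ and $|A|\le C/\eps$. The part over $\{\langle x,Qx\rangle\le2\pi-\delta\}$ consists of two graphs with $|D^2f_j|=o(1)$.

In particular {\rm(L2)} holds with twice the radius and with $\eta/2$, and {\rm(L3)} and {\rm(L4)} hold with their right hand sides halved.
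\end{proposition}

\begin{proof}
By Lemma \ref{planar}, the set $\{|z|\ge\eps^{-1/6}\}$ is bounded by two spheres, one on each sheet, and $\omega$ maps each of them diffeomorphically to $\Sp^{m-1}$. By Proposition \ref{local} and $\langle\omega,\nu\rangle\ge1/3$, the map $\omega$ is a submersion on this set. So each fibre $\Gamma$ is a compact one-manifold with two boundary points.

Parametrize $\Gamma$ so that its velocity has $\xi$-component $1$. The velocity then lies within $o(1)$ of $\xi+\nu^\perp$, and its real part is parallel to $\omega$. Hence
\begin{equation}\label{fibre}
\dot r=\frac{\cos\theta+o(1)}{\langle\omega,\nu\rangle},\qquad\dot\theta=v\big(\sin\theta+o(1)\big).
\end{equation}
The levels of $\theta$ in $[\delta,\pi-\delta]$ can therefore be crossed only upwards. A closed component would contain a critical point of $r$, where $\theta$ is close to $\pi/2$, and this is impossible. So $\Gamma$ is a single arc from sheet $0$ to sheet $1$, and it meets each of these levels exactly once, transversally.

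Let $r_E$ be the value of $r$ at $\Gamma\cap E$. The arc has three consecutive parts. On the first, $\theta\le\delta$ and $r$ increases. On the second, $\delta\le\theta\le\pi-\delta$ and $|d\log r/d\theta|\le C\eps/\delta$, so that $r=(1+o(1))r_E$. On the third, $\theta\ge\pi-\delta$ and $r$ decreases.

Extend $\Gamma$ radially in both sheets to a path from $p_0$ to $p_1$. By \eqref{height} and Lemma \ref{planar},
$$\pi=-\int_{p_0}^{p_1}y\cdot dx=\frac12\langle\omega,Q\omega\rangle r_E^2\,\big(1+O(\delta)+o(1)\big).$$
As $r_E$ does not depend on $\delta$, this proves \eqref{ellipsoid}. The other assertions follow from the monotonicity of $r$ on the first and third parts, Proposition \ref{local} and Lemma \ref{planar}, since $\delta$ can be taken arbitrarily small.
\end{proof}

\section{Evolution of the opening matrix}

By Proposition \ref{global}, conditions (L2)--(L4) improve themselves. It remains to control (L1). Let $\lambda(t)$ be the largest eigenvalue of $Q(t)$.

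\begin{proposition}\label{dynamics}
Let $[a,b]$ be an interval of mature times and put $\eps_a=\eps(a)$. Suppose that on $[a,b]$
\begin{equation}\label{hyp}
\eps_a/2\le\eps(t)\le2\eps_a,\qquad\dist(P_0(t),P_0(a))\le\sqrt{\eps_a}.
\end{equation}
Then there is a continuous function
\begin{equation}\label{rate}
\n(t)=\frac1{\sigma(t)}\exp\Big(-\frac{\pi+o(1)}{2\lambda(t)}\Big)
\end{equation}
such that for all $t\in[a,b]$
\begin{gather}
\eps(t)=\eps_a-\frac2m\int_a^t\n+o(\eps_a),\label{trace}\\
|Q^\circ(t)|\le\max\big\{|Q^\circ(a)|-(\eps_a-\eps(t)),\,0\big\}+o(\eps_a),\label{rounding}\\
\dist(P_0(t),P_0(a))\le C\eps_a .\label{drift}
\end{gather}
The error terms do not depend on the length of the interval.
\end{proposition}

\begin{proof}
We define $\theta$, $M$ and $\dd$ in the fixed coordinates adapted at time $a$. There $P_j(t)$ is the graph of a matrix $S_j(t)=O(\sqrt\eps)$. Coordinates adapted at time $t$ are obtained by a translation and the unitary matrix $\exp(i\arctan S_0)=I+o(1)$. With this choice $Q=S_1-S_0+o(\eps)$. The two normalizations of $\theta$ differ by $o(1)$, which does not affect \eqref{curv} or \eqref{fibre}. By Proposition \ref{local} and Lemma \ref{planar},
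\begin{equation}\label{dsin}
\dd\le C|\sin\theta|+o(1)\qquad\text{on }L_t .
\end{equation}

Let $\Phi$ have the centre $(z_0,t_0)=(X(b),b+\sigma(b))$. Since $\mathfrak e\le\eps^{10}$, it follows from \eqref{ode} that
$$t_0-t=(1+O(\eps))\sigma(t),\qquad|X(t)-z_0|\le C\eps^9\sqrt{\sigma(t)} .$$
Lemma \ref{planar} and \eqref{tail} now show that at all times in $[a,b]$
\begin{equation}\label{averages}
\begin{gathered}
\int\Phi=2+O(\eps^2),\qquad\int M\Phi=S_0+S_1+o(\eps),\\
-\int\cos\theta\,M\,\Phi=Q+o(\eps).
\end{gathered}
\end{equation}
The first relation and \eqref{mono} give
\begin{equation}\label{W}
\int_a^b\!\!\int|W|^2\Phi\le C\eps^2 .
\end{equation}

\textbf{Step 1: integrals over the rim.} Fix a small $\delta>0$. For $\alpha\in[\delta,\pi-\delta]$ put
$$\N_\alpha=\int_{\{\theta=\alpha\}}|\nabla\theta|\,\nu\otimes\nu\;\Phi,\qquad\N=\N_{\pi/2},\qquad\n=\tr\N .$$
We claim that \eqref{rate} holds and that
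\begin{equation}\label{N}
\N_\alpha=\N+o(\n),\qquad\langle\N,Q\rangle=(\lambda+o(\eps))\,\n .
\end{equation}
Scale so that $\sigma(t)=1$, and parametrize $\{\theta=\alpha\}$ by $\omega$, with $r=r_\alpha(\omega)$. The tangent spaces of this level set are within $o(1)$ of $\nu^\perp$. So its volume element is $(1+o(1))\,r_{\pi/2}^{m-1}\langle\omega,\nu\rangle^{-1}d\omega$. By \eqref{fibre} and \eqref{ellipsoid},
$$r_\alpha-r_{\pi/2}=\frac{\log\sin\alpha+o(1)}{v\langle\omega,\nu\rangle},\qquad\frac{r_{\pi/2}}{2v}=\frac{1+o(1)}{\langle\omega,\nu\rangle},$$
where $v$ is evaluated at $r_{\pi/2}\,\omega$. Moreover $|z-z_0|^2=r^2+o(1)$ and $|\nabla\theta|=(1+o(1))v\sin\alpha$. Thus $\N_\alpha=\int\rho_\alpha\,\nu\otimes\nu\,d\omega$, where
$$\rho_\alpha=(1+o(1))(\sin\alpha)^{1-\langle\omega,\nu\rangle^{-2}}\rho_{\pi/2},\qquad\rho_{\pi/2}=\exp\Big(-\frac{\pi+o(1)}{2\langle\omega,Q\omega\rangle}\Big).$$
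Powers of $\eps$ have been absorbed in the last exponent.

For fixed $\delta'>0$, the set where $\langle\omega,Q\omega\rangle\ge(1-\delta'/2)\lambda$ contains a spherical cap whose size depends only on $\delta'$. This proves \eqref{rate}. It also shows that the set where $\langle\omega,Q\omega\rangle\le(1-\delta')\lambda$ contributes $o(\n)$ to $\N_\alpha$. Hence only directions with $\langle\omega,Q\omega\rangle=(1-o(1))\lambda$ matter. For these $\nu=\omega+o(1)$, because $|Q\omega|\le\lambda$. This proves \eqref{N}.

\textbf{Step 2: the total curvature.} We show that
\begin{equation}\label{energy}
\int_a^t\!\!\int|A|^2\Phi\le C\int_a^t\n+C\eps^2 .
\end{equation}
Let $\chi_0=(1+\cos\theta)/2$ and $\chi_1=(1-\cos\theta)/2$. Define
$$M_j(t)=\frac{\int\chi_jM\Phi}{\int\chi_j\Phi}=O(\sqrt\eps),\qquad\psi=\sum_{j=0}^1\chi_j|M-M_j|^2 .$$
Since $\int\chi_j(M-M_j)\Phi=0$, the time derivatives of the $M_j$ do not contribute to the derivative of $\int\psi\Phi$. With the $M_j$ frozen, \eqref{M} gives
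$$\Box\psi\le\big(-2+C(\dd+\sqrt\eps)\big)|A|^2 .$$
By \eqref{dsin} there is a fixed $\delta_0>0$ such that $\Box\psi\le-|A|^2$ unless $\theta\in[\delta_0,\pi-\delta_0]$. On the latter set $|A|^2\le2|\nabla\theta|^2$ by \eqref{curv}. The coarea formula, \eqref{N} and \eqref{mono} imply
$$\frac d{dt}\int\psi\Phi\le-\int|A|^2\Phi+C\n .$$
At time $a$ we have $S_0=0$, so $\int\psi\Phi\le\int|M|^2\Phi\le C\eps^2$. Integration gives \eqref{energy}.

\textbf{Step 3: the motion of $Q$.} We apply \eqref{mono} to $U=-\cos\theta\,M$. Where $\theta\notin[\delta,\pi-\delta]$, it follows from \eqref{M} and \eqref{dsin} that
$$|\Box U|\le C(\dd+|\sin\theta|)|A|^2\le C\delta|A|^2 .$$
On a grim reaper cylinder with tangent planes $\R\xi\oplus\nu^\perp$, where $\nu$ is constant, we have $U=\zeta(\theta)\,\nu\otimes\nu$ with $\zeta(\theta)=-\sin\theta\cos^2\theta$. On such a cylinder, therefore, $\Box U=-\zeta''(\theta)|\nabla\theta|^2\nu\otimes\nu$. In general $\Box U$ is a quadratic form in $A$ depending smoothly on $\theta$ and the tangent plane. So Proposition \ref{local} gives
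$$\Box U=\big(-\zeta''(\theta)\,\nu\otimes\nu+o(1)\big)|\nabla\theta|^2\qquad\text{where }\delta\le\theta\le\pi-\delta .$$
Now $\zeta'(\pi)-\zeta'(0)=2$. By the coarea formula and \eqref{N},
$$\Big|\int\Box U\,\Phi+2\N\Big|\le(C\delta+o(1))\,\n+C\delta\int|A|^2\Phi .$$
We integrate in time and use \eqref{averages}, \eqref{W} and \eqref{energy}. As $\delta$ is arbitrary, we obtain
$$Q(t)=Q(a)-2\int_a^t\N+o\Big(\eps+\int_a^t\n\Big).$$
Taking the trace shows that $\int_a^t\n\le C\eps$. So the error term is $o(\eps)$, and \eqref{trace} follows. Next apply \eqref{mono} to $M$. By \eqref{M}, \eqref{W} and \eqref{energy}, the integral $\int M\Phi$ changes by at most $C\eps$. With \eqref{averages} this proves \eqref{drift}.

\textbf{Step 4: the trace-free part.} Let $B(t)$ be the trace-free part of $Q(a)-2\int_a^t\N$, so that $B=Q^\circ+o(\eps)$. The largest eigenvalue of a trace-free symmetric matrix $B$ is at least $|B|/\sqrt{m(m-1)}$. Hence \eqref{N} implies $\langle\N,B\rangle\ge\n|B|/m$ whenever $|B|\ge\delta\eps_a$. At such times
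$$\frac d{dt}|B|=-\frac{2\langle\N,B\rangle}{|B|}\le-\frac2m\,\n .$$
Consequently $|B(t)|\le\max\{|B(a)|-\frac2m\int_a^t\n,\ \delta\eps_a\}$. Together with \eqref{trace} this gives \eqref{rounding}.
\end{proof}

\begin{proposition}\label{trap}
There is $\eps_*=\eps_*(m,\Lambda)>0$ such that a flow which has a mature time with $\eps<\eps_*$ and $|Q^\circ|<\eps/8$ contracts to a round double disc.
\end{proposition}

\begin{proof}
Let $a$ be such a time. Consider the maximal interval starting at $a$ which consists of mature times satisfying \eqref{hyp}, and let $b$ be its supremum. By \eqref{rate} and \eqref{trace}, $\int_a^bdt/\sigma$ is finite. So $\sigma$ is bounded below by a positive number. The curvature is then bounded by Proposition \ref{global}, and $b<T$.

By \eqref{trace} and \eqref{rounding} we have $\eps\le(1+o(1))\eps_a$ and $|Q^\circ|\le\eps/3$ on this interval. By Proposition \ref{global} and \eqref{drift}, conditions (L2)--(L4) and the second condition in \eqref{hyp} also hold with a uniform margin. All of these therefore persist up to and slightly beyond $b$, and so does maturity. It follows that $\eps(b)=\eps_a/2$. Then \eqref{rounding} gives $|Q^\circ(b)|=o(\eps)$.

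We can thus repeat the argument, and we obtain times $a_k$ with $\eps(a_k)=2^{-k}\eps_a$. Since $\eps^{-100}\sigma$ decreases, the diameter, which is at most $C\sqrt{\sigma/\eps}$, tends to zero. Hence $a_k\to T$. As $t\to T$, we conclude from \eqref{rounding} and \eqref{ode} that
$$\eps\to0,\quad|Q^\circ|=o(\eps),\quad\sigma=(1+o(1))(T-t),\quad|X(t)-X|=o(\sqrt\sigma)$$
for some point $X$. Summing \eqref{drift} over $k$ shows that $P_0(t)$ converges to a plane $P$, with $\dist(P_0(t),P)\le C\eps(t)$. Part (b) of Definition \ref{round} now follows from Lemma \ref{planar} and the interior estimates.

Next let $\tau=-\log\sigma$. We claim that
\begin{equation}\label{loglog}
\eps\log\tau\to\pi/2 .
\end{equation}
By \eqref{trace}, $\eps(t')\ge(1-o(1))\eps(t)$ for $a\le t'\le t$. Since $\lambda=(1+o(1))\eps$, it follows from \eqref{rate} and \eqref{trace} that
$$\tau(t)-\tau(a_k)\le\exp\frac{\pi+o(1)}{2\eps(t)}\qquad\text{for }t\in[a_k,a_{k+1}].$$
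Adding these bounds over the preceding intervals gives $\limsup\eps\log\tau\le\pi/2$. Conversely, fix $\delta\in(0,1/2)$. For late $t$ let $t'\in(a,t)$ be the first time with $\eps(t')=(1+\delta)\eps(t)$. Proposition \ref{dynamics} applies on $[t',t]$ and yields
$$(\delta-o(1))\,\eps(t)\le C\tau(t)\exp\Big(-\frac{\pi-o(1)}{2(1+\delta)\eps(t)}\Big).$$
This proves \eqref{loglog}.

By \eqref{ellipsoid} and \eqref{loglog}, on the rim $E_t$ we have
$$r=(1+o(1))\sqrt{2\pi\sigma/\eps}=(1+o(1))R(t),\qquad v=(1+o(1))V(t).$$
So Proposition \ref{global} gives (a). Where $r\le R(t)/2$, both sheets are graphs of small slope on backward parabolic cylinders of radius $\sqrt\sigma$, and hence $|A|\le C/\sqrt\sigma=o(V)$. Where $r\ge R(t)/2$, we have $v\le3V$, and \eqref{curv} and \eqref{ellipsoid} give $|A|=V(\sin\theta+o(1))$. Together with the last assertion of Proposition \ref{local}, this proves (c).

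Finally consider a limit as in (d), with scale factors $\ell_n$. If its angle takes only the values $0$ and $\pi$, then its tangent plane is everywhere $P$, and it is a plane. Otherwise \eqref{curv} shows that $V(t_n)/\ell_n$ is bounded. If this ratio tends to zero along a subsequence, the limit is a plane by (c). If not, it is a grim reaper cylinder by Proposition \ref{local}.
\end{proof}

\section{Equivariant spheres}

In this section $F_0$ is equivariant and satisfies \eqref{ricci}, and constants may depend on $F_0$. We first collect what we need from \cite{SS}. One has
$$L_t=\{\gamma_t(u)\,\omega:\ u\in[0,\pi],\ \omega\in\Sp^{m-1}\},$$
where $\gamma_t$ is a loop in $\C$ that meets the origin only at its end points. Write $r=|\gamma|$, let $d\ell$ be arc length, $\nu$ the outer normal, $k$ the curvature and $p=\langle\gamma,\nu\rangle/r^2$. The differential of the polar angle is $p\,d\ell$. The loop moves with velocity $-h\nu$, where $h=k+(m-1)p$, and $d\theta=h\,d\ell$. Furthermore:
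\begin{enumerate}[\rm(i)]
\item $p\ge cr$ and $k-p\ge cr$, with $c>0$ independent of $t$ \cite[Lemmas 2.7 and 3.4]{SS}.
\item The opening angle $\phi(t)=\int p\,d\ell$ decreases \cite[Lemma 3.7]{SS}.
\item There are $t_n\to T$, points $z_n\in\gamma_{t_n}$ and factors $a_n\to\infty$ with $a_n|z_n|\to\infty$, such that the pointed curves $a_n(\gamma_{t_n}-z_n)$ converge smoothly to a grim reaper \cite[proof of Theorem A]{SS}.
\end{enumerate}
The angle $\beta$ between $\nu$ and the position vector satisfies $\cos\beta=rp$ and $d\beta=-(k-p)d\ell$. By (i) it decreases from $\pi/2$ to $-\pi/2$. So $r$ first increases and then decreases along the loop, and
\begin{equation}\label{turning}
\int(k-p)\,d\ell=\pi,\qquad\int h\,d\ell=\pi+m\phi .
\end{equation}

The next lemma is close to Viana's theorem \cite{Vi}, whose proof also combines the enclosed area with the monotonicity formula. We give a proof that covers the whole class \eqref{ricci}.

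\begin{lemma}\label{closing}
The loop shrinks to the origin and $\phi\to0$ as $t\to T$. The area $\mathcal A=\frac12\int r^2p\,d\ell$ satisfies $\mathcal A\ge\pi(T-t)$ and $\mathcal A/(T-t)\to\pi$.
\end{lemma}

\begin{proof}
Since $p\le1/r$, property (iii) provides arcs of $\gamma_{t_n}$ whose lengths tend to zero and on which $\int(k-p)d\ell\to\pi$. By \eqref{turning} and (i), it follows that $(\max r)^2\le\int r\,d\ell\to0$ at the times $t_n$. As $\max r$ decreases, the loop shrinks to the origin.

Let $G(r)$ be a smooth function of $r^2$ with $G(0)=0$. By Stokes' theorem, $\int G(r)p\,d\ell$ is the enclosed area, counted with multiplicity and with the weight $G'(r)/r$. Hence
\begin{equation}\label{area}
\frac d{dt}\int G(r)\,p\,d\ell=-\int\frac{G'(r)}r\,h\,d\ell .
\end{equation}
In particular $\mathcal A'=-(\pi+m\phi)$. Since $\mathcal A\to0$, we get $\pi(T-t)\le\mathcal A\le C(T-t)$.

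It remains to show that $\phi\to0$. Fix $\delta>0$, let $s\to0$, and split the integral of $p\,d\ell\,dt$ over the times $[T-2s,T-s]$ into three parts.

The region $r\ge\sqrt s/\delta$ contributes at most $C\delta^2s$, by the bound on $\mathcal A$.

For the region $r\le\rho:=\delta\sqrt s$ we use \eqref{area} with $G=\rho^2r^2/(\rho^2+r^2)$. Here $0\le G\le\rho^2$, $G'\ge0$, and $G'/r\ge1/2$ for $r\le\rho$. As $0\le p\le h$, this region also contributes at most $C\delta^2s$.

The remaining part of the loop has length at most $(2+\phi)\sqrt s/\delta$. Formula \eqref{mono} with $u=\theta^2$ and centre $(0,T)$ shows that $\int_0^T\!\int h^2\Phi<\infty$. So $\iint h^2d\ell\,dt=o(\sqrt s)$ on this part. By the Cauchy--Schwarz inequality it contributes $o(s)$.

In view of (ii) we obtain $\phi(T-s)\le C\delta^2+o(1)$, and the lemma follows.
\end{proof}

\begin{proposition}\label{entry}
The flow of $F_0$ has mature times with $Q^\circ=0$ and arbitrarily small $\eps$.
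\end{proposition}

\begin{proof}
Put $s=T-t$ and $\tau=-\log s$, and regard $\phi$ as a function of $\tau$. At late times the loop bounds a convex region inside a sector of angle $\phi$. The loop moves inwards, so these sectors are nested. After a rotation they all contain the positive real axis. The region then lies between the graphs of a convex function $u_0$ and a concave function $u_1$ on an interval $[0,\varrho(t)]$, and $|u_j(x)|\le x\tan\phi$. By convexity, $|u_j'|\le3\tan\phi$ on $[0,\varrho/2]$. From $\pi s\le\mathcal A\le\varrho^2\tan\phi$ we get $\varrho\ge\sqrt{s/\phi}$.

The two sheets of $L_t$ are given by $Df_j(x)=u_j(|x|)\,x/|x|$. Let $\tau_0$ be large and $\phi_0=\phi(\tau_0)$. Lemma \ref{interior} applies from time $\tau_0$ on, with $b=C\phi_0$, $K=\phi_0^{-1/2}/2$ and $N=2$. Together with \eqref{graph} it gives, for $\tau\ge\tau_0+1$ and $|x|\le\sqrt s$,
\begin{equation}\label{slow}
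\Big|\frac{d\phi}{d\tau}\Big|+\sqrt s\,|D^3f_j|+s|D^4f_j|\le C_1\phi_0\big(e^{-(\tau-\tau_0)/4}+\phi_0\big),
\end{equation}
where $C_1$ is independent of $\tau_0$.

We also need a lower bound for $\phi$. The functions $u_j$ solve
$$u_t=\frac{u_{xx}}{1+u_x^2}+(m-1)\frac{xu_x-u}{x^2+u^2}.$$
Both numerators are non-positive for $u_1$ and non-negative for $u_0$. Therefore the positive, smooth, even function $w=(u_1-u_0)/x$ satisfies
$$w_t\ge w_{xx}+\frac{m+1}x\,w_x .$$
That is, $w$ is a radial supersolution of the heat equation on $\R^{m+2}$. The function $s^{1/10}\big(20(m+2)-x^2/s\big)$ is a subsolution. At late times, the set where it is non-negative lies in $\{x\le\varrho/2\}$. Comparing $w$ with a small multiple of it and evaluating at $x=0$, we find $\phi\ge ce^{-\tau/10}$.

Choose $D\ge1$ with $4C_1e^{-D/4}\le\frac14e^{-D/8}$. By the lower bound just proved, there are arbitrarily large $\tau_0$ with $\phi(\tau_0+D)\ge e^{-D/8}\phi_0$. For such $\tau_0$, integrating \eqref{slow} from $\tau_0+D$ gives
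$$\tfrac12e^{-D/8}\phi_0\le\phi\le\phi_0\quad\text{on }\ \mathcal I=\big[\tau_0+4|\log\phi_0|,\ \tau_0+200|\log\phi_0|\big].$$

We check that $L_t$, marked by the two poles, is a lens for $\tau\in\mathcal I$. Here $\sigma=\mathcal A/\pi=(1+o(1))s$ and $Q=\tan\phi\cdot I$. Condition (L1) follows from \eqref{turning}. Condition (L2) follows from the slope bound and $\varrho\ge\sqrt{s/\phi}$. By \eqref{slow} we have $\mathfrak e\le C\phi_0^2$, which gives (L3). Also by \eqref{slow}, $u_1-u_0\ge\phi\sqrt s/2$ at $x=\sqrt s$. Since $u_1-u_0$ is concave, $\mathcal A\ge\varrho\,\phi\sqrt s/4$. So $\varrho\le C\sqrt s/\phi$, which gives (L4).

Over $\mathcal I$ the quantity $\sigma$ decreases by the factor $(1+o(1))\phi_0^{196}$. Hence the right end point of $\mathcal I$ is mature.
\end{proof}

\section{Perturbation and pinching}

\noindent\textbf{Proof of Theorem A.}
One number $\Lambda$ serves for all Lagrangian immersions in a small $C^1$-neighbourhood of $F_0$. By Proposition \ref{entry}, the flow $F$ of $F_0$ has a mature time $a$ with $\eps<\eps_*(m,\Lambda)$ and $Q^\circ=0$. The hypotheses of Proposition \ref{trap} are open conditions on the flow over a compact interval $[t_-,a]\subset(0,T)$. It therefore suffices to show that $C^1$-close initial data give smoothly close flows on this interval.

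After reparametrization, a nearby flow is a normal graph $F+u$ as long as $u$ is small in $C^1$. It solves
$$\partial_tu=a^{kl}\nabla_k\nabla_lu+B .$$
The scalar coefficients $a^{kl}$ form a positive definite matrix. Both $a^{kl}$ and $B$ are smooth functions of the base point, $t$, $u$ and $\nabla u$, and $B$ vanishes when $u$ and $\nabla u$ do. Differentiating once, we see that $w=|u|^2+|\nabla u|^2$ satisfies
$$\partial_tw-a^{kl}\nabla_k\nabla_lw\le-c|\nabla^2u|^2+C\sqrt w\,\big(|\nabla^2u|^2+|\nabla^2u|\big)+Cw\le C'w$$
while $w$ is small. By the maximum principle, $w$ stays as small as we wish up to time $a$. White's theorem then bounds the curvature and its derivatives at positive times. So the perturbed flow exists on $[0,a]$, and by interpolation it is smoothly close to $F$ on $[t_-,a]$. Proposition \ref{trap} completes the proof.\hfill$\square$

\medskip
\noindent\textbf{Proof of Theorem B.}
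Let $A^\circ$ be the trace-free part of the symmetric cubic form $\langle A(\cdot,\cdot),J\,\cdot\rangle$. Then
$$|A^\circ|^2=|A|^2-\frac3{m+2}|H|^2 .$$
Consider closed connected immersed Lagrangians $\Sigma_n$ with $|A^\circ|\le\delta_n|H|$ and $\delta_n\to0$. By Theorem A it suffices to show that a subsequence converges in $C^1$ to the Whitney sphere, after dilations, unitary motions and reparametrizations.

Let $\eta_1>0$ be small. For $q\in\Sigma_n$ let $\rho(q)$ be the supremum of the radii $\rho$ such that a neighbourhood of $q$ is a graph $y=Df(x)$ with $|D^2f|\le\eta_1$ over the ball $B_\rho$ in the tangent plane at $q$. Scale so that $\inf\rho=2$. Choose $q_n$ with $\rho(q_n)\le3$ and move its image to the origin.

In such a graph the cubic form is $D^3f$ and the metric is $I+(D^2f)^2$. So the euclidean trace-free part of $D^3f$ satisfies
$$|(D^3f)^\circ|\le C(\delta_n+\eta_1^2)|D^3f| .$$
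The symbol of the operator $u\mapsto(D^3u)^\circ$ has squared norm $\frac{m-1}{m+2}|\xi|^6$, which is positive for $\xi\ne0$. By Mikhlin's multiplier theorem,
\begin{equation}\label{korn}
\|D^3u\|_{L^s}\le C_s\|(D^3u)^\circ\|_{L^s},\qquad1<s<\infty,
\end{equation}
for compactly supported $u$. We fix $\eta_1$ so small that $CC_s\eta_1^2\le1/4$ for $s=2m$ and $s=4m$. Normalize $f(0)=0$, apply \eqref{korn} to the product of $f$ with a cut-off function, and absorb the term containing $D^3f$. This bounds $f$ uniformly in $W^{3,4m}(B_1)\subset C^{2,3/4}(B_1)$.

We now apply the Arzel\`a--Ascoli theorem in these graphs, as in the usual compactness theorem for immersions (compare \cite{Br}). A subsequence of $(\Sigma_n,q_n)$ converges in the pointed $C^1$ sense to a complete connected Lagrangian immersion $\Sigma$. The limit is not a plane, since otherwise $\rho(q_n)\to\infty$. The third derivatives of the potentials converge weakly in $L^{4m}$ and the metrics converge uniformly. Hence $A^\circ=0$ almost everywhere on $\Sigma$.

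In a graph this equation reads $(D^3f)^\circ=\mathcal B(D^2f)\,D^3f$, where $\mathcal B$ is smooth and $|\mathcal B|\le C\eta_1^2$. Applying \eqref{korn} with $s=2m$ to cut-off difference quotients gives $f\in W^{4,2m}_{\rm loc}\subset C^3$. By induction $f\in W^{k,2m}_{\rm loc}$ for all $k$, so $\Sigma$ is smooth.

By the theorem of \cite{RU,BCM} quoted after \eqref{pinch}, the complete manifold $\Sigma$ covers a Whitney sphere, and hence is one. Since $\Sigma$ is compact and the $\Sigma_n$ are connected, $\Sigma_n$ is diffeomorphic to $\Sp^m$ for large $n$, and the $C^1$-convergence is global.\hfill$\square$

\end{document}
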